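\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmM}{Main Theorem}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}\def\P{\mathbb{P}}\def\E{\mathbb{E}}\def\B{\mathbb{B}}
\def\T{\mathbb{T}}\def\eps{\varepsilon}
\def\Fam{{\sf Fam}}\def\area{{\rm Area}}\def\Supp{{\rm Supp}}
\def\Sing{{\sf Sing}}\def\diam{{\rm diam}}\def\tr{{\sf tr}}
\def\SL{{\sf SL}}\def\GL{{\sf GL}}\def\PGL{{\sf PGL}}\def\Mat{{\sf Mat}}

\begin{document}

\title[Stationary measures on Markov surfaces]
{Stationary measures on Markov surfaces: subgroups, moments and heavy tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
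Let a random walk on a non-elementary subgroup of the mapping class group of the
four punctured sphere act on a complex Markov surface. We show that its stationary
probability measures have compact support and that they are invariant if the walk
has a finite first moment. We list them when the subgroup contains a twist. We also
determine the surfaces on which the moment condition can be dropped. On each of the
others we construct a symmetric walk with a non-invariant stationary measure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Markov surfaces}
Let $\Fam$ be the family of affine cubic surfaces $S$ given by
\begin{equation}
P(x,y,z):=x^2+y^2+z^2+xyz-Ax-By-Cz=D,
\end{equation}
with $(A,B,C,D)\in\C^4$. They are the relative $\SL_2(\C)$-character varieties of the
four punctured sphere. The \textbf{Cayley cubic} corresponds to $(0,0,0,4)$.

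\subsection{Vieta involutions}
The maps
\begin{align*}
s_x(x,y,z)&=(A-x-yz,\,y,\,z),\\
s_y(x,y,z)&=(x,\,B-y-zx,\,z),\\
s_z(x,y,z)&=(x,\,y,\,C-z-xy)
\end{align*}
are polynomial involutions of $\C^3$ which preserve $P$. They generate the group
$\Gamma=\Z/2\Z\star\Z/2\Z\star\Z/2\Z$, which has finite index in the extended
mapping class group, and also in $\PGL_2(\Z)$. We write $|g|$ for the word length of
$g\in\Gamma$ and $\deg g$ for its degree as a polynomial map, so that
$\deg g\le 2^{|g|}$.

A subgroup of $\Gamma$ is \textbf{non-elementary} if it is not virtually cyclic; it then
contains a non-abelian free group. A \textbf{twist} is a conjugate of a non-zero power of
$T_x=s_zs_y$, $T_y=s_xs_z$ or $T_z=s_ys_x$. Every subgroup of finite index contains
twists.

\subsection{The symplectic measure}
The $2$-form
$$\area=\frac{dx\wedge dy}{2z+xy-C}$$
extends to a holomorphic symplectic form on $S\setminus\Sing(S)$, and $\Gamma$ preserves it
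up to sign. Suppose that $S$ is defined over $\R$ and that the smooth part of $S(\R)$ has a
bounded component. We denote its closure by $S(\R)_c$ and say that $S$ \textbf{has a
compact sphere}. The normalized measure $|\area|$ on $S(\R)_c$ is the
\textbf{symplectic measure} $\nu_\R$. It is $\Gamma$-invariant.

\subsection{Random dynamics}
Let $\mu$ be a probability measure on $\Gamma$, and let $\Gamma_\mu$ be the group generated
by its support. We call $\mu$ \textbf{non-degenerate} if its support generates $\Gamma$ as a
semigroup. A probability measure $\nu$ on $S(\C)$ is \textbf{$\mu$-stationary} if
$\nu=\sum_g\mu(g)g_*\nu$.

Cantat, Dupont and Martin-Baillon \cite{CDMB} treat the case
$\Supp(\mu)=\{s_x,s_y,s_z\}$. They prove that an ergodic stationary measure is then either
uniform on a finite orbit or equal to $\nu_\R$. They expect the same conclusion when
$\Gamma_\mu=\Gamma$ and $\mu$ has an exponential moment. We prove the following.

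\begin{thmM}
Let $S\in\Fam$. Let $\mu$ be a probability measure on $\Gamma$ such that $\Gamma_\mu$ is
non-elementary, and let $\nu$ be a $\mu$-stationary probability measure on $S(\C)$.
\begin{enumerate}
\item The support of $\nu$ is compact.
\item The measure $\nu$ is $\Gamma_\mu$-invariant if
\begin{equation}\label{M1}
\sum_g\mu(g)\,|g|<+\infty,
\end{equation}
and also if
\begin{equation}\label{M2}
\mu\text{ is non-degenerate and }\sum_g\mu(g)\log\deg g<+\infty .
\end{equation}
\item Suppose that $\nu$ is invariant and ergodic, and that $\Gamma_\mu$ contains a twist.
Then either $\nu$ is uniform on a finite orbit of $\Gamma_\mu$, or $S$ has a compact sphere
and $\nu=\nu_\R$.
\end{enumerate}
\end{thmM}

Since $\deg T_x^n$ grows linearly with $n$, Condition~\eqref{M2} allows measures whose first
moment for the word length is infinite.

It is natural to ask whether the classification holds for every non-degenerate $\mu$, with
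no moment condition at all. The answer depends on the surface.

\begin{thmB}
Let $S\in\Fam$.
\begin{enumerate}
\item Suppose that $S$ has a compact sphere and is not the Cayley cubic. Then there is a
symmetric probability measure $\mu$ of finite entropy, with $\Supp(\mu)=\Gamma$, which has an
ergodic stationary measure on $S(\R)_c$ that is not invariant.
\item For every other surface and every non-degenerate $\mu$, an ergodic stationary measure
on $S(\C)$ is uniform on a finite orbit or equal to $\nu_\R$. On the Cayley cubic it is enough
that $\Gamma_\mu$ be non-elementary.
\end{enumerate}
\end{thmB}

Two questions are not settled here. First, if $\Gamma_\mu$ has no twist, we show that
stationary measures are invariant but we do not list the invariant measures. The same problem is
open on projective surfaces \cite{CD:survey}. Second, our counterexamples have very heavy
tails, and we do not know whether \eqref{M2} is the weakest sufficient moment condition.

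\subsection{Earlier work and methods}
In \cite{CDMB}, invariance is deduced from the theorem of Brown and Rodriguez Hertz
\cite{BRH}. That theorem only asks for a logarithmic moment, but it concerns closed real
surfaces. For a subgroup of $\Gamma$, there is in general no known reduction to a real surface.
On complex surfaces, Roda \cite{Roda} builds on \cite{BEFRH} and \cite{CD:Crelle} to prove
invariance for finitely supported $\mu$. Nerri\`ere \cite{Nerriere} applies her theorem to
finitely supported, non-elementary, purely loxodromic, non-dissipative walks on
${\sf Aut}(\C^2)$. He also obtains compact support, and he expects these results to persist
under optimal moment conditions.

We use none of these rigidity theorems. Invariance comes from a short entropy inequality
(Theorem~\ref{thm:entropy}), applied to spaces of jets of curves. The inequality is close in
spirit to the subcritical projection estimates in the multislicing method of B\'enard and He
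\cite{BH}, which B\'enard and Zhang \cite{BZ} apply to compactly supported walks on closed
manifolds. It contains the zero exponent case of the invariance principle of Ledrappier and
Crauel \cite{Crauel}. Formulas relating Furstenberg entropy and dimension are given in
\cite{BL}. Other borrowed ideas are credited where they are used.

\section{The Markov surfaces and their conic fibrations}

\subsection{Real points and compact invariant sets}\label{par:real}
Each $S\in\Fam$ is irreducible and normal. Its singular points are finite in number, and they
are the fixed points of $\Gamma$. We use two results of Benedetto and Goldman \cite{BG} and of
Cantat and Loray \cite{CL}; see \cite[\S\S 2.2 and 3.2]{CDMB}.
\begin{enumerate}
\item[(R1)] If $S$ is real, the smooth part of $S(\R)$ has at most one bounded component, and
its closure is homeomorphic to a sphere.
\item[(R2)] If $Y\subset S(\C)$ is non-empty, compact, $\Gamma$-invariant and without isolated
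point, then $S$ has a compact sphere and $Y=S(\R)_c$.
\end{enumerate}

\subsection{The fibration by $x$}\label{par:conics}
The group $\Gamma_x=\langle s_y,s_z\rangle$ preserves the function $x$; define $\Gamma_y$ and
$\Gamma_z$ likewise. For $x\ne\pm2$, write $x=-(\tau+\tau^{-1})$ and introduce coordinates
$(u,v)$ by
\begin{equation}\label{eq:uv}
(y,z)=\gamma(x)+u\,(1,\tau)+v\,(1,\tau^{-1}),\qquad
\gamma(x)=\frac{(2B-xC,\;2C-xB)}{4-x^2}.
\end{equation}
The equation of $S$ becomes $(4-x^2)uv=Q(x)$, where
\begin{equation}\label{eq:Q}
Q(x)=D+Ax-x^2+\frac{(B+C)^2}{4(2+x)}+\frac{(B-C)^2}{4(2-x)} .
\end{equation}
A direct computation gives
\begin{gather*}
s_y(u,v)=(\tau^{-2}v,\tau^2u),\qquad s_z(u,v)=(v,u),\\
T_x(u,v)=(\tau^2u,\tau^{-2}v).
\end{gather*}
The Hamiltonian vector field of $x$ is
$(2z+xy-C)\partial_y-(2y+xz-B)\partial_z$. It is affine in $(y,z)$, hence complete. Its flow
$\phi_x^t$ preserves $\area$ and multiplies $u$ by $e^{t(\tau-\tau^{-1})}$ and $v$ by the
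inverse of this number. We only use real times $t$.

If $x=-2\cos\theta\in\,]-2,2[$ and $Q(x)\neq0$, the orbits of $\phi_x$ in the fiber are circles,
and $T_x$ rotates each of them by the angle $2\theta$. If moreover $S$ is real and $Q(x)>0$,
the real points of the fiber form exactly one such circle, namely $v=\bar u$.

\section{Dynamics at infinity}

\subsection{Escaping regions}
Let $\|\cdot\|$ be the sup norm on $\C^3$, with balls $\B(q,r)$. Set
$R=\max(4,|A|,|B|,|C|)$ and
$$U(s_x)=\{(x,y,z)\in S\;;\ |x|\ge|y|\ge R\text{ and }|x|\ge|z|\ge R\}.$$
Define $U(s_y)$ and $U(s_z)$ similarly. Regions of this kind go back to Bowditch
\cite{Bowditch}; compare \cite[\S4]{CDMB}. On $U(s_x)$ we have
$|B-y-xz|\ge(R-2)|x|\ge2|x|$. Hence, for distinct generators $s$ and $s'$,
\begin{equation}\label{eq:pingpong}
q\in U(s)\quad\Longrightarrow\quad s'q\in U(s')\ \text{ and }\ \|s'q\|\ge2\|q\|.
\end{equation}

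\begin{lem}\label{lem:edge}
Let $h=s_k\cdots s_1$ be a reduced word which is not in $\Gamma_x$. Let $(q_m)$ go to infinity in
$S$, with $x(q_m)$ bounded. Then the three coordinates of $hq_m$ go to infinity, and
$hq_m\in U(s_k)$ for large $m$. In particular, $(x,x\circ h)\colon S\to\C^2$ is proper.
\end{lem}

\begin{proof}
Let $j$ be the first index with $s_j=s_x$. The points $s_{j-1}\cdots s_1q_m$ go to infinity,
and their first coordinate is bounded. The equation of $S$ is monic in each variable, so both
$y$ and $z$ go to infinity along this sequence. Applying $s_x$ replaces $x$ by a number
equivalent to $-yz$, which gives a point of $U(s_x)$. Now apply \eqref{eq:pingpong}.
\end{proof}

An \textbf{end} is an infinite sequence $\xi=(s_1,s_2,\ldots)$ of generators with
$s_{j+1}\ne s_j$. It is \textbf{irrational} if each generator occurs infinitely often. There are
only countably many other ends. Set
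$$K_\xi=\{q\in S\;;\ s_k\cdots s_1q\notin U(s_k)\text{ for all }k\ge1\}.$$

\begin{lem}\label{lem:twoends}
If $\xi\ne\xi'$ are irrational ends, then $K_\xi\cap K_{\xi'}$ is bounded.
\end{lem}

\begin{proof}
After applying the common prefix of $\xi$ and $\xi'$, we may assume that $s_1\ne s_1'$. Suppose
that a sequence of points of $K_\xi\cap K_{\xi'}$ goes to infinity. If one coordinate is bounded
along a subsequence, Lemma~\ref{lem:edge} contradicts the definition of $K_\xi$. Otherwise some
point $q$ of the sequence lies in some $U(s)$. One of $s_1$, $s_1'$ differs from $s$, and
\eqref{eq:pingpong} shows that $q\notin K_\xi$ or $q\notin K_{\xi'}$.
\end{proof}

\subsection{Random paths and compact support}
Endow $\Omega=\Gamma^\N$ with $\mu^\N$. For $\omega=(f_0,f_1,\ldots)$ set
$f^n_\omega=f_{n-1}\cdots f_0$. Let $F(\omega,q)=(\sigma\omega,f_0q)$, where $\sigma$ is the
shift. If $\nu$ is stationary, $F$ preserves $\mu^\N\otimes\nu$, and $F$ is ergodic when $\nu$
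is.

Assume that $\Gamma_\mu$ is non-elementary. With no moment condition, the random walk converges
almost surely to the boundary of $\Gamma$, and the limit has an atomless law
\cite[\S7]{Kaimanovich}. We apply this to $(f^n_\omega)^{-1}$. For almost every $\omega$ we get
an end $\xi(\omega)=(s_1,s_2,\ldots)$ such that, for each $k$, the reduced word of
$f^n_\omega$ has $s_k\cdots s_1$ as a right factor for all large $n$. By \eqref{eq:pingpong},
\begin{equation}\label{eq:escape}
q\notin K_{\xi(\omega)}\quad\Longrightarrow\quad\|f^n_\omega q\|\to+\infty .
\end{equation}
For almost every pair $(\omega,\omega')$, the ends $\xi(\omega)$ and $\xi(\omega')$ are
irrational and distinct.

\begin{pro}\label{pro:compact}
If $\Gamma_\mu$ is non-elementary, every $\mu$-stationary probability measure $\nu$ on $S(\C)$
has compact support.
\end{pro}

\begin{proof}
By Poincar\'e recurrence for $F$ and \eqref{eq:escape}, $\nu(K_{\xi(\omega)})=1$ for almost
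every $\omega$. Choose two such $\omega$ with distinct irrational ends, and apply
Lemma~\ref{lem:twoends}.
\end{proof}

Similar recurrence arguments appear in \cite{CDMB,Nerriere}. Note that the support $Y$ of $\nu$
satisfies $gY\subset Y$ for $g\in\Supp(\mu)$. If $\nu$ has an atom, the atoms of maximal mass
form a finite $\Gamma_\mu$-invariant set. Thus {\sl an ergodic stationary measure is either
atomless or uniform on a finite orbit}.

\subsection{Distortion on the support}

\begin{pro}\label{pro:distortion}
Let $\Gamma_\mu$ be non-elementary, and let $\nu$ be an atomless stationary measure with support
$Y$. Assume \eqref{M1} or \eqref{M2}. There is a $\mu$-integrable function $\ell\ge1$ such that,
for all $g\in\Supp(\mu)$ and $q\in Y$,
\begin{equation}\label{eq:distortion}
g\,\B(q,e^{-\ell(g)})\subset\B(gq,1)\quad\text{and}\quad
g^{-1}\B(gq,e^{-\ell(g)})\subset\B(q,1).
\end{equation}
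\end{pro}

\begin{proof}
Assume \eqref{M1}, and fix $\rho\ge R$ with $\|q\|\le\rho$ on $Y$. It is enough to find $c>1$
such that $g\,\B(q,c^{-|g|})\subset\B(gq,1)$ whenever $g\in\Gamma$, $q\in S$ and
$\|q\|,\|gq\|\le\rho$. Indeed, this statement also applies to the pair $(g^{-1},gq)$.

Write $g=s_k\cdots s_1$ in reduced form, and set $q_j=s_j\cdots s_1q$. Suppose that $0<j<k$ and
$q_j\in U(s)$. One of $s_j$, $s_{j+1}$ differs from $s$. By \eqref{eq:pingpong}, the norm
increases from $q_j$ to one of the two extremities of the path, so $\|q_j\|\le\rho$.
Consequently a point $q_j$ of norm $>\rho$ lies in no $U(s)$, and one of its coordinates has
modulus $<R$.

By Lemma~\ref{lem:edge} there is $\rho_1>\rho$ with the following property, and the analogous
ones for $y$ and $z$: if $p\in S$, $\|p\|>\rho_1$ and $|x(p)|<R$, then $s_xp$ lies in $U(s_x)$
and has norm $>\rho$. So if $\|q_j\|>\rho_1$ and $|x(q_j)|<R$, neither $s_j$ nor $s_{j+1}$ is
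equal to $s_x$, and $q_{j\pm1}$ have the same first coordinate as $q_j$.

Cut the word $g$ at the indices $j$ with $\|q_j\|\le\rho_1$. By the last paragraph, each piece
$b$ belongs to $\Gamma_x$, $\Gamma_y$ or $\Gamma_z$, and it is applied to a point of norm
$\le\rho_1$. Such a piece fixes one coordinate, and each of its letters is affine in the other
two. Hence $\|b\|\le c_0^{|b|}$ on $\B(0,\rho_1+2)$, with $c_0$ independent of $b$. By the
Cauchy inequalities, $b$ is $c^{|b|}$-Lipschitz on $\B(0,\rho_1+1)$. Composing the pieces gives
the claim.

Now assume \eqref{M2}. By (R2), $Y=S(\R)_c$. Let $\mathcal K$ be the closure of the bounded
component of $\R^3\setminus Y$. It is compact, semi-algebraic and $\Gamma$-invariant, it contains
$Y$, and it is the closure of its interior. For such a set, Paw\l ucki and Ple\'sniak \cite{PP}
provide $c,r>0$ such that
$$\sup_{\mathcal K}|\partial_ip|\le c\,(\deg p)^r\sup_{\mathcal K}|p|$$
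for every polynomial $p$ and every $i$. Iterating this and summing the Taylor series, we get
$$|p(q+w)-p(q)|\le\big(e^{3c(\deg p)^r\|w\|}-1\big)\sup_{\mathcal K}|p|$$
for $q\in\mathcal K$ and $w\in\C^3$. Apply this to the coordinates of $g$ and $g^{-1}$, which are
bounded on $\mathcal K$ uniformly in $g$. Since $\deg g^{-1}\le(\deg g)^2$, as for every
automorphism of $\C^3$, we can take for $\ell(g)$ a multiple of $1+\log\deg g$.
\end{proof}

\section{Invariant measures}

The use of twists to produce invariant flows is due to Goldman \cite{Goldman}; see also
\cite{CD:invariant,CDMB}. The additional difficulty for a subgroup is to identify the real
structure which carries the measure.

\begin{lem}\label{lem:curves}
A non-elementary subgroup $G\subset\Gamma$ preserves no algebraic curve in $S$. An atomless
$G$-invariant probability measure gives zero mass to every curve.
\end{lem}

\begin{proof}
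If $G$ preserves a curve, a subgroup of finite index preserves an irreducible curve. The
automorphism group of an irreducible affine curve is virtually solvable. So some non-elementary
subgroup fixes this curve pointwise, and preserves measures with unbounded support. This
contradicts Proposition~\ref{pro:compact}. Finally, an irreducible curve of positive mass would
have a finite $G$-orbit, since distinct irreducible curves meet in a finite set.
\end{proof}

\begin{pro}\label{pro:invariant}
Let $G\subset\Gamma$ be a non-elementary subgroup containing a twist. If $\nu$ is an atomless
$G$-invariant probability measure on $S(\C)$, then $S$ has a compact sphere and $\nu=\nu_\R$.
\end{pro}

\begin{proof}
Conjugating $G$ and permuting the coordinates, we assume that $T_x^k\in G$ for some $k\ge1$. The
support $Y$ of $\nu$ is compact. Let $Y'$ be the set of points of $Y$ with
$x\notin2\cos(\pi\Q)$ and $Q(x)\ne0$. By Lemma~\ref{lem:curves} it has full measure, so it is
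dense in $Y$. We write $x_h=x\circ h$.

\smallskip
\textbf{Step 1. Local structure.}
At a point of $Y'$ we have $uv\ne0$, and the $T_x^k$-orbit is bounded. Hence $|\tau|=1$ and
$x\in\,]-2,2[$. On the $\phi_x$-orbit of this point, $T_x^k$ is an irrational rotation. By unique
ergodicity, $\nu$ is invariant under $\phi_x$. Consequently, for every $h\in G$, the function
$x_h$ is real on $Y$ and $\nu$ is invariant under its Hamiltonian flow.

Let $Z$ be the union of $\Sing(S)$ and of the set where all the $dx_h$, $h\in G$, are
proportional. It is algebraic and $G$-invariant, and $Z\neq S$ by Lemma~\ref{lem:edge}. So $Z$ is
finite, by Lemma~\ref{lem:curves}. Near a point of $Y\setminus Z$, two of the functions $x_h$
form a system of holomorphic coordinates. There, $Y$ is contained in the real surface on which
both coordinates are real. It is also invariant under their two Hamiltonian flows, which are
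independent. Thus $Y\setminus Z$ is a smooth real surface without boundary. The two flows
preserve both $\nu$ and $|\area|$, so $\nu$ is locally a constant multiple of $|\area|$ on
$Y\setminus Z$.

\smallskip
\textbf{Step 2. The radius of the circles.}
Fix $h\in G\setminus\Gamma_x$ and a fiber of $x$ which meets $Y'$. Let $u\to\infty$ in this fiber,
and apply the letters of $h$ one at a time. Before the first letter $s_x$, the formulas of
\S\ref{par:conics} show that $y$ and $z$ are both equivalent to expressions $\tau^ju$. From the
first $s_x$ on, each new coordinate is equivalent to minus the product of the two others, by
Lemma~\ref{lem:edge}. Therefore $x_h\sim\pm\tau^mu^n$, where the sign, $m$ and $n\ge2$ depend only
on $h$. Formula \eqref{eq:uv} is symmetric under $(\tau,u,v)\mapsto(\tau^{-1},v,u)$. Hence
$x_h\sim\pm\tau^{-m}v^n$ as $v\to\infty$, with the same sign.

These are the two extreme terms of the Laurent polynomial $x_h$ on the fiber. If $(u,v)$ is a
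point of $Y'$, then $x_h$ is real on the circle $(e^{it}u,e^{-it}v)$. Its extreme Fourier
coefficients are therefore conjugate, which gives $u^n=\bar v^n$. So $|u|=|v|$ and $Q(x)^n>0$ on
$Y'$.

The function $x$ takes infinitely many real values on $Y'$. Hence, for some $n$-th root of unity
$\zeta$, the rational function $Q/\zeta$ has real coefficients. As $Q\sim-x^2$ at infinity,
$\zeta=\pm1$. So $Q$ has real coefficients, and $A,D\in\R$. Split $Y'=Y_+\sqcup Y_-$ according to
the sign $\eps$ of $Q(x)$. On $Y_\eps$ we have $v=\eps\bar u$. By \eqref{eq:uv}, complex
conjugation coincides on $Y_\eps$ with the rational map
$$\iota_\eps(x,y,z)=\big(x,\ \eps\,(y,z)+\bar\gamma(x)-\eps\gamma(x)\big),$$
where $\bar\gamma$ is obtained by conjugating the coefficients of $\gamma$.

\smallskip
\textbf{Step 3. If $\nu(Y_\eps)>0$, then $(\bar B,\bar C)=\eps(B,C)$.}
Choose $\eps'$ such that $Y_\eps\cap h^{-1}Y_{\eps'}$ has positive measure. This set is Zariski
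dense in $S$. On it, and hence on $S$, we have $\iota_{\eps'}\circ h=\bar h\circ\iota_\eps$, where
$\bar h$ is the automorphism of $\C^3$ with conjugate coefficients.

Suppose that $\bar\gamma-\eps\gamma\ne0$. It vanishes at infinity, so it has a pole
$x_0\in\{2,-2\}$. By Lemma~\ref{lem:edge} there is $p\in S$ with $x(p)=x_0$ and $x_h(p)\ne\pm2$.
Near $p$, the map $\iota_{\eps'}\circ h$ is bounded and $\bar h\circ\iota_\eps$ is not. This
contradiction gives $\bar\gamma=\eps\gamma$, as claimed.

\smallskip
\textbf{Step 4. Conclusion.}
Suppose that $\nu(Y_-)>0$. Then $B$ and $C$ are purely imaginary, and \eqref{eq:Q} shows that $Q$
is concave on $]-2,2[$. Let $I$ be a component of $\{Q<0\}\cap\,]-2,2[$ which meets $x(Y_-)$. The
set $Y\cap x^{-1}(I)$ is contained in the annulus
$$\mathcal A=\{x\in I,\ v=-\bar u\}.$$
By Step 1, it is open and closed in $\mathcal A$ away from the finite set $Z$, so it equals
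$\mathcal A$. By concavity, $I$ has an endpoint $\pm2$ near which $Q$ stays away from $0$. Near
this endpoint $|u|^2=-Q(x)/(4-x^2)$ is unbounded, and so is $\mathcal A$. This contradicts the
compactness of $Y$.

Thus $\nu(Y_+)=1$. By Steps 2 and 3, $S$ is real and $Y\subset S(\R)$. By Step 1, $Y\setminus Z$ is
a union of bounded components of $S(\R)\setminus Z$. By (R1) it is equal to
$S(\R)_c\setminus Z$ and is connected. So $\nu=\nu_\R$.
\end{proof}

\section{Entropy and invariance}

This section does not depend on the previous ones. Let a countable group act by $C^1$
diffeomorphisms on a submanifold $M$ of $\R^d$, preserving a submanifold $N\subset M$. Let $\mu$
be a probability measure on the group. Let $\nu$ be an ergodic stationary measure with compact
support $Y\subset M$, such that $\nu(N)=1$. We assume that there is a $\mu$-integrable function
$L\geq0$ such that, for $g\in\Supp(\mu)$,
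\begin{equation}\label{eq:bilip}
g|_Y\text{ is $2^{L(g)}$-bi-Lipschitz, and }\|(D_qg)^{\pm1}\|\le2^{L(g)}\text{ for }q\in Y.
\end{equation}
The Oseledets theorem then applies to the derivative cocycle on $TN$.

\begin{thm}\label{thm:entropy}
Let $\lambda\ge0$. Denote by $V_\omega(q)\subset T_qN$ the space of vectors whose Lyapunov exponent
along $\omega$ is $<\lambda$. Assume that
\begin{enumerate}
\item[(a)] all Lyapunov exponents on $TN$ are $\ge-\lambda$;
\item[(b)] $V_\omega(q)\cap V_{\omega'}(q)=\{0\}$ for $\mu^\N\otimes\mu^\N\otimes\nu$-almost
every $(\omega,\omega',q)$.
\end{enumerate}
Then $g_*\nu=\nu$ for every $g\in\Supp(\mu)$.
\end{thm}

The idea is the following. Knowing $f^n_\omega q$ with precision $r$ determines $q$ with precision
$re^{\lambda n}$. Knowing this for two independent $\omega$ determines $q$ with precision
$re^{-\lambda n}$. Submodularity then bounds the Furstenberg entropy by a second difference of the
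entropy of $\nu$ across scales, and such differences cannot stay positive.

\begin{proof}
All logarithms in this proof, including those which define the exponents, are in base $2$. We write
$H$ for Shannon entropy and $I$ for mutual information. Let $X$, $\omega$, $\omega'$ be independent,
with laws $\nu$, $\mu^\N$, $\mu^\N$. Fix $n\ge1$ and set $m=\lfloor\lambda n\rfloor$. Let $\mathbf f$
and $\mathbf f'$ be the first $n$ coordinates of $\omega$ and $\omega'$, and set $f=f^n_\omega$,
$f'=f^n_{\omega'}$.

\smallskip
\textbf{Step 1. Furstenberg entropy.}
Set $I_1=I(f_0;f_0X)\in[0,+\infty]$. It vanishes if and only if $f_0X$ is independent of $f_0$, that
is, if and only if $\nu$ is invariant. The variable $f^{n-1}_\omega X$ has law $\nu$, and $f_{n-1}$
is a bijection which is independent of $(X,f_0,\ldots,f_{n-2})$. So the chain rule gives
$$I(\mathbf f;fX)=I_1+I(f_0,\ldots,f_{n-2};f^{n-1}_\omega X).$$
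By induction, $I(\mathbf f;fX)=nI_1$.

For $t\in\Z$, let $[q]_t$ be the dyadic cube of side $2^{-t}$ containing $q$. Set
$\Phi(t)=H([X]_t)$; this is a finite non-decreasing function of $t$. Since $fX$ has law $\nu$,
\begin{equation}\label{eq:mutual}
\Phi(t)-H([fX]_t\mid\mathbf f)=I(\mathbf f;[fX]_t)\longrightarrow nI_1\qquad(t\to+\infty).
\end{equation}

\textbf{Step 2. Submodularity.}
Denote by $H^*$ the entropy conditioned on $(\mathbf f,\mathbf f')$. Set
$$U=[fX]_t,\quad U'=[f'X]_t,\quad W_-=[X]_{t-m},\quad W_+=[X]_{t+m}.$$
We have $H^*(W_+)\le H^*(U,U',W_-)+H^*(W_+\mid U,U')$, and submodularity gives
$$H^*(U,U',W_-)+H^*(W_-)\le H^*(U,W_-)+H^*(U',W_-).$$
The pairs $(\mathbf f,U)$ and $(\mathbf f',U')$ play symmetric roles, and
$H^*(W_\pm)=\Phi(t\pm m)$. Therefore
\begin{equation}\label{eq:submod}
2I(\mathbf f;[fX]_t)\le 2\Phi(t)-\Phi(t+m)-\Phi(t-m)+\mathcal E_t,
\end{equation}
where $\mathcal E_t=2H^*(W_-\mid U)+H^*(W_+\mid U,U')$.

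\smallskip
\textbf{Step 3. The error term.}
Define, with derivatives taken on $T_XN$,
$$a_n=\log\|(D_Xf)^{-1}\|,\qquad
b_n=\min_{|w|=1}\log\max\big(|D_Xf\,w|,\,|D_Xf'\,w|\big).$$
Consider the random sets
$$\mathcal C_t=\{q\in Y\;;\ [fq]_t=U\},\qquad
\mathcal C'_t=\{q\in\mathcal C_t\;;\ [f'q]_t=U'\}.$$
They contain $X$, and they are determined by the conditioning variables in the two terms of
$\mathcal E_t$. A set of diameter $\delta$ meets at most $(2+2^s\delta)^d$ cubes of side $2^{-s}$.
Hence
\begin{align*}
H^*(W_-\mid U)&\le d\,\E\log(2+2^{t-m}\diam\,\mathcal C_t),\\
H^*(W_+\mid U,U')&\le d\,\E\log(2+2^{t+m}\diam\,\mathcal C'_t).
\end{align*}
By \eqref{eq:bilip}, $2^t\diam\,\mathcal C_t\le\sqrt d\,2^{L(f_0)+\cdots+L(f_{n-1})}$. So the
integrands are dominated, uniformly in $t$, by an integrable function, and the sets $\mathcal C_t$
shrink to $X$. As $N$ is locally closed and $Y\subset\overline N$, they lie in $N$ for large $t$.
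Differentiability at $X$ now gives
$$\limsup_t2^t\diam\,\mathcal C_t\le2\sqrt d\,2^{a_n},\qquad
\limsup_t2^t\diam\,\mathcal C'_t\le2\sqrt d\,2^{-b_n}.$$
By Fatou's lemma there is a constant $c_d$, depending only on $d$, such that
\begin{equation}\label{eq:error}
\limsup_{t\to+\infty}\mathcal E_t\le2d\,\E(a_n-m)^++d\,\E(m-b_n)^++c_d .
\end{equation}

\textbf{Step 4. Conclusion.}
The numbers $\Delta_t=\Phi(t+m)-\Phi(t)$ are non-negative, so
$\liminf_t(\Delta_{t-m}-\Delta_t)\le0$. Combining this with \eqref{eq:mutual}, \eqref{eq:submod} and
\eqref{eq:error}, we obtain
\begin{equation}\label{eq:final}
2nI_1\le2d\,\E(a_n-m)^++d\,\E(m-b_n)^++c_d .
\end{equation}

We now let $n$ vary. By (a), $\limsup a_n/n\le\lambda$ almost surely. The exponents of the quotient
cocycle on $TN/V_\omega$ are all $\ge\lambda$. Hence
$$|D_Xf\,w|\ge2^{(\lambda-o(1))n}\,{\rm dist}(w,V_\omega(X)),$$
uniformly in $w$, and similarly for $\omega'$. By (b), a unit vector cannot be close to both
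$V_\omega(X)$ and $V_{\omega'}(X)$. So $\liminf b_n/n\ge\lambda$ almost surely.

Finally, $|a_n|/n$ and $|b_n|/n$ are bounded by $\frac1n\sum_{j<n}(L(f_j)+L(f'_j))$, which is
uniformly integrable. Thus the right-hand side of \eqref{eq:final} is $o(n)$, and $I_1=0$.
\end{proof}

\section{Stationary measures}

Throughout this section, $\Gamma_\mu$ is non-elementary, $\mu$ satisfies \eqref{M1} or \eqref{M2},
and $\nu$ is an ergodic atomless stationary measure on $S(\C)$ with support $Y$. We fix the function
$\ell$ of Proposition~\ref{pro:distortion}. Multiplicities of exponents are counted over $\C$.

\subsection{Lyapunov exponents}
By \eqref{eq:distortion} and the Cauchy inequalities, the Oseledets theorem applies to the derivative
cocycle on $\C^3$. The finite set $\Sing(S)$ has measure zero. The form $dP$ is invariant and
trivializes the quotient $\C^3/TS$, so the exponent of this quotient is $0$, by recurrence. The
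Jacobian determinants are equal to $\pm1$. Hence there is $\lambda\ge0$ such that the exponents are
$\lambda,-\lambda$ on $TS$, and $\lambda,0,-\lambda$ on $\C^3$.

Until \S\ref{par:proof} we assume that $\lambda>0$. We denote by $E^s_\omega(q)$ the line of exponent
$-\lambda$.

\subsection{Stable manifolds}
The next lemma is a form of the stable manifold theorem. We include the proof because our maps are only
controlled on the small balls of \eqref{eq:distortion}. We write $q_n=f^n_\omega q$ and
$v_n=D_qf^n_\omega(v)$.

\begin{lem}\label{lem:stable}
For almost every $(\omega,q)$ and every $v\in E^s_\omega(q)$, there is a unique point
$\psi_{\omega,q}(v)\in\C^3$ such that
\begin{equation}\label{eq:shadow}
f^n_\omega(\psi_{\omega,q}(v))=q_n+v_n+O(e^{-3\lambda n/2}).
\end{equation}
The map $\psi_{\omega,q}$ is an injective holomorphic immersion of $E^s_\omega(q)$ into $S$, with
values in $K_{\xi(\omega)}$. It depends measurably on $(\omega,q)$, it maps $0$ to $q$, and
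\begin{equation}\label{eq:equiv}
f_0\circ\psi_{\omega,q}=\psi_{F(\omega,q)}\circ D_qf_0 .
\end{equation}
\end{lem}

\begin{proof}
Set $\eps=\lambda/10$ and $J_j=D_{q_j}f_j$. The function
$$\beta(\omega,q)=\sup_{n\ge0}e^{-(\lambda+\eps)n}\|(D_qf^n_\omega)^{-1}\|$$
is finite almost everywhere, and $\log\beta\circ F-\log\beta$ is integrable. By the ergodic theorem and
recurrence, $\log\beta\circ F^j=o(j)$. We also have $\ell(f_j)=o(j)$ almost surely. Write
$$f_j^{-1}(q_{j+1}+w)=q_j+J_j^{-1}w+R_j(w).$$
Then there is $c=c(\omega,q)$ such that, for $i\ge j\ge0$,
\begin{gather*}
\|(J_{i-1}\cdots J_j)^{-1}\|\le c\,e^{\lambda(i-j)+\eps i},\qquad
\|v_j\|\le c\,e^{(\eps-\lambda)j}\|v\|,\\
\|D_wR_j\|\le c\,e^{\eps j}\|w\|\quad\text{for }\|w\|\le e^{-\eps j}/c .
\end{gather*}

Fix $\rho>0$, and let $\|v\|\le\rho$. Consider the sequences $(u_j)_{j\ge j_0}$ in $\C^3$ whose norm
$\sup_je^{3\lambda j/2}\|u_j\|$ is at most $\rho$. The points $q_j+v_j+u_j$ form an orbit if and only if
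$$u_j=J_j^{-1}u_{j+1}+R_j(v_{j+1}+u_{j+1})$$
for all $j\geq j_0$. Since $\lambda+\eps<3\lambda/2$, this is equivalent to
$$u_j=\sum_{i\ge j}(J_{i-1}\cdots J_j)^{-1}R_i(v_{i+1}+u_{i+1}).$$
By the estimates above, the right-hand side is $O(e^{(4\eps-2\lambda)j})$, and the map it defines on our
space of sequences has Lipschitz constant $O(e^{(3\eps-\lambda)j_0})$. The implied constants depend only on
$c$, $\rho$ and $\lambda$. For large $j_0$ this map is thus a contraction of the ball of radius $\rho$. Its
fixed point is holomorphic in $v$ and measurable in $(\omega,q)$. Pulling $q_{j_0}+v_{j_0}+u_{j_0}$ back by
$f^{j_0}_\omega$ gives $\psi_{\omega,q}(v)$. As $\rho$ is arbitrary, this proves existence and uniqueness.

Uniqueness implies \eqref{eq:equiv} and $\psi_{\omega,q}(0)=q$. If $v\ne0$, then $v_n$ dominates the error term
in \eqref{eq:shadow}. By the Cauchy inequalities it also dominates the derivative of this term with respect to
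$v$. So $\psi_{\omega,q}$ is an injective immersion. Its image lies in $S$ because $P$ is invariant and
continuous, and in $K_{\xi(\omega)}$ by \eqref{eq:escape}.
\end{proof}

As in \cite{CD:Crelle,CDMB}, Liouville's theorem forces these curves to depend on $\omega$.

\begin{lem}\label{lem:germs}
For almost every $(\omega,\omega',q)$, the curves $\psi_{\omega,q}$ and $\psi_{\omega',q}$ have distinct germs
at $q$.
\end{lem}

\begin{proof}
Suppose that the germs coincide. View the two curves as injective immersions $\psi,\psi'\colon\C\to S$. Consider
the set of pairs $(t,t')$ such that $\psi$ near $t$ and $\psi'$ near $t'$ parametrize the same germ. It is the graph
of a biholomorphism between two non-empty open subsets of $\C$. It is closed in $\C^2$, because two distinct smooth
germs meet at an isolated point. Gluing two copies of $\C$ along this graph therefore gives a connected Hausdorff
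Riemann surface $\mathcal R$.

This surface has a non-constant holomorphic map to $\C^3$, so it is not compact. It contains $\C$, so its universal
cover is $\C$. Each of the two inclusions $\C\to\mathcal R$ lifts to an injective entire function, which is onto.
Hence both copies are equal to $\mathcal R$, and
$$\psi(\C)=\psi'(\C)\subset K_{\xi(\omega)}\cap K_{\xi(\omega')}.$$
By Lemma~\ref{lem:twoends} and Liouville's theorem, this happens with probability zero.
\end{proof}

\subsection{Lifting to spaces of jets}
Distinct germs may be tangent, so Theorem~\ref{thm:entropy} does not apply directly. We remove the tangency by lifting
the dynamics. Set $M_0=\C^3$, $N_0=S\setminus\Sing(S)$ and
$$M_{k+1}=\P(TM_k),\qquad N_{k+1}=\P(TN_k)\subset M_{k+1}.$$
The group $\Gamma$ acts holomorphically on these manifolds. The preimage $Y_k\subset M_k$ of $Y$ is compact. We embed
each $M_k$ smoothly in a Euclidean space.

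\begin{lem}\label{lem:tame}
Condition \eqref{eq:bilip} holds on $Y_k$, with $L$ a constant multiple of $\ell$.
\end{lem}

\begin{proof}
We show by induction that there is $c_k$ with the following property. For $g\in\Supp(\mu)$ and $p\in Y_k$, the derivative
of $g$ is bounded by $e^{c_k\ell(g)}$ on the ball of radius $e^{-c_k\ell(g)}$ around $p$, and the same holds for $g^{-1}$
around $gp$.

For $k=0$ this follows from \eqref{eq:distortion}. Assume it for $k$, and cover $Y_k$ by finitely many holomorphic charts.
On smaller balls, of radius $e^{-c\ell(g)}$, the maps $g^{\pm1}$ take their values in a single chart. The Cauchy
inequalities then bound their second derivatives by $e^{c'\ell(g)}$. The derivative of
$(p,[w])\mapsto(gp,[D_pg\,w])$ is bounded by a fixed polynomial in $\|Dg\|$, $\|(Dg)^{-1}\|$ and $\|D^2g\|$. This gives the
property for $k+1$.

The Lipschitz bounds follow for points at distance less than $e^{-c_k\ell(g)}$. For the other pairs they follow from the
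boundedness of $Y_k$.
\end{proof}

A \textbf{lift of order $k$} is a measurable section $\jmath_k\colon N_0\to N_k$ with two properties. First,
$g\circ\jmath_k=\jmath_k\circ g$ holds $\nu$-almost everywhere, for each $g\in\Supp(\mu)$. Thus
$\nu_k=(\jmath_k)_*\nu$ is an ergodic stationary measure carried by $Y_k$. Second, the exponents of $\nu_k$ on $TN_k$ are
$-\lambda$, with multiplicity one, and numbers $\ge\lambda$. The identity is a lift of order $0$. Given a lift, we still
denote by $E^s_\omega(p)\subset T_pN_k$ the line of exponent $-\lambda$.

\begin{lem}\label{lem:dichotomy}
Let $\jmath_k$ be a lift of order $k$, and suppose that $\nu$ is not invariant. Then $E^s_\omega(p)$ is almost surely equal
to a line $E^s(p)$ which does not depend on $\omega$, and $\jmath_{k+1}=E^s\circ\jmath_k$ is a lift of order $k+1$.
\end{lem}

\begin{proof}
Let $\theta_p$ be the law of $E^s_\omega(p)$, and let $\alpha(p)$ be the largest mass of an atom of $\theta_p$. If $\alpha=0$
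almost everywhere, then Theorem~\ref{thm:entropy} applies to $\nu_k$, by Lemma~\ref{lem:tame}. So $\nu_k$ is invariant, and so
is $\nu$. This is excluded.

Hence, for $p$ in a set of positive measure, $\theta_p$ has an atom $E$. The conditional probability of the event
$\{E^s_\omega(p)=E\}$ given $f_0,\ldots,f_{n-1}$ is
$$\theta_{f^n_\omega p}\big(\{D_pf^n_\omega(E)\}\big).$$
By L\'evy's zero-one law, it tends to $1$ on this event. So $\alpha(f^n_\omega p)\to1$ with positive probability. By the
ergodic theorem, $\alpha=1$ almost everywhere. This gives the equivariant line field $E^s$.

Along this section, the tangent space to the fiber of $N_{k+1}\to N_k$ is ${\rm Hom}(E^s,TN_k/E^s)$. Its exponents are the
numbers $\chi+\lambda$, where $\chi\ge\lambda$ is an exponent of $\nu_k$. The remaining exponents of $\nu_{k+1}$ are those of
$\nu_k$. So $\jmath_{k+1}$ is a lift.
\end{proof}

\subsection{Proof of the Main Theorem}\label{par:proof}
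Assertion (1) is Proposition~\ref{pro:compact}, and Assertion (3) follows from Proposition~\ref{pro:invariant}. For
Assertion (2), the ergodic decomposition allows us to assume that $\nu$ is ergodic, and then that it is atomless. If
$\lambda=0$, Theorem~\ref{thm:entropy} applies to $N_0\subset M_0$, with $V_\omega(q)=\{0\}$, and $\nu$ is invariant.

Suppose that $\lambda>0$ and that $\nu$ is not invariant. Lemma~\ref{lem:dichotomy} provides lifts $\jmath_k$ of all orders.
Define germs of immersed curves in $N_k$ as follows: $\psi^0_{\omega,q}=\psi_{\omega,q}$, and $\psi^{k+1}_{\omega,q}(v)$ is the
tangent line to $\psi^k_{\omega,q}$ at the parameter $v$. They all satisfy \eqref{eq:equiv}. We claim that, almost surely,
\begin{equation}\label{eq:jets}
\psi^k_{\omega,q}(0)=\jmath_k(q)\quad\text{for all }k\ge0.
\end{equation}
This holds for $k=0$. Assume it for $k$. Differentiating \eqref{eq:equiv} at $0$ gives
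$$Df^n_\omega\big(D_0\psi^k_{\omega,q}(v)\big)=D_0\psi^k_{F^n(\omega,q)}(v_n).$$
By recurrence, $\|D_0\psi^k_{F^n(\omega,q)}\|$ is bounded along a subsequence. So the vector $D_0\psi^k_{\omega,q}(v)$ has a
negative exponent, and it spans $E^s(\jmath_k(q))$ when $v\ne0$. This is \eqref{eq:jets} for $k+1$.

Thus, for almost every $(\omega,\omega',q)$, the curves $\psi_{\omega,q}$ and $\psi_{\omega',q}$ have the same iterated tangent
lines at $q$. Write them near $q$ as graphs over a common linear coordinate. The point $\psi^k(0)$ determines the derivatives of
the graph up to order $k$. So the two graphs have the same Taylor series, and they coincide. This contradicts
Lemma~\ref{lem:germs}. \qed

\section{Heavy tails}

We now prove Theorem B. In \S\S\ref{par:angles}--\ref{par:records}, $S$ has a compact sphere $\Sigma=S(\R)_c$ and is not the
Cayley cubic. We denote by $\Sigma^0$ the smooth part of $\Sigma$, which is connected. By the proof of
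Proposition~\ref{pro:invariant}, applied to $\nu_\R$, almost every point of $\Sigma$ satisfies $x\in\,]-2,2[$ and $Q(x)>0$. At
such a point we define $\theta\in\,]0,\pi[$ by $x=-2\cos\theta$.

\subsection{Independence of the rotation angles}\label{par:angles}

\begin{lem}\label{lem:angles}
For $\nu_\R$-almost every $o\in\Sigma$, the number $\pi$ and the numbers $\theta(go)$, for
$g\in\Gamma_x\backslash\Gamma$, are linearly independent over $\Q$.
\end{lem}

\begin{proof}
Let $g_1,\ldots,g_r$ lie in distinct cosets, and set $x_i=x\circ g_i$. Let $m_1,\ldots,m_r$ be integers, not all zero. It is enough
to show that the analytic function $\sum m_i\,\theta\circ g_i$ is not constant on any open subset of $\Sigma^0$ on which it is
defined. If it were, then on some open subset of $S(\C)$ we would have
\begin{equation}\label{eq:relation}
\sum_im_i\,\frac{dx_i}{\sqrt{4-x_i^2}}=0 .
\end{equation}

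The fibers $\{x=\pm2\}$ are the conics
$$(y\pm z)^2-By-Cz+4\mp2A-D=0.$$
Both are double lines only if $B=C=-C$ and $4-2A-D=4+2A-D=0$, that is, only for the Cayley cubic. So one of them is reduced, and
$4-x_i^2$ vanishes to order one along some curve of $S$. For $j\ne i$, the function $4-x_j^2$ does not vanish identically on this
curve, because $(x_i,x_j)$ is proper by Lemma~\ref{lem:edge}.

Thus the functions $4-x_i^2$ have distinct classes in $\C(S)^*$ modulo squares. By Kummer theory, their square roots are linearly
independent over $\C(S)$. Then \eqref{eq:relation} gives $m_i\,dx_i=0$ for all $i$, a contradiction.
\end{proof}

We fix $o\in\Sigma^0$ which satisfies this lemma for each of the three coordinates. Kronecker's theorem gives the following
property, and its analogues for $y$ and $z$.
\begin{enumerate}
\item[(K)] If $b_1,\ldots,b_r$ lie in distinct cosets $\Gamma_xb_i$, then for every $n_0$ the tuples $(T_x^nb_io)_{i\le r}$,
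$n\ge n_0$, are dense in the product of the $\phi_x$-orbits of the points $b_io$.
\end{enumerate}

\subsection{Moving finitely many points}

\begin{lem}\label{lem:dense}
If $b_1,\ldots,b_r\in\Gamma$ are distinct, the $\Gamma$-orbit of $(b_1o,\ldots,b_ro)$ is dense in $\Sigma^r$.
\end{lem}

\begin{proof}
Call an element of $\Gamma$ \emph{full} if its reduced word contains the three generators. If $c\notin\Gamma_x$, then
$T_x^ncT_x^{-n}$ is full for all large $n$, and similarly for $y$ and $z$. It follows that any $c\ne1$ becomes full after successive
conjugations by high powers of $T_x$, $T_y$, $T_z$. Indeed, if $c$ is not full after the first two conjugations, it is a long word in
$s_x$ and $s_z$, so it is not in $\Gamma_z$.

Consequently, the set $\mathcal G$ of those $g$ for which all the $gb_ib_j^{-1}g^{-1}$, $i\ne j$, are full is not empty. If
$g\in\mathcal G$, then $T_x^ng\in\mathcal G$ for large $n$, and the $gb_i$ lie in distinct cosets of $\Gamma_x$. By (K), the closure of
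$\{(gb_io)_i\,;\ g\in\mathcal G\}$ is invariant under all the maps $\phi_x^{t_1}\times\cdots\times\phi_x^{t_r}$. The same holds for
$\phi_y$ and $\phi_z$.

The three Hamiltonian vector fields span the tangent plane at every point of $\Sigma^0$. So their flows generate a transitive group on
$\Sigma^0$, and the product maps generate a transitive group on $(\Sigma^0)^r$. The lemma follows.
\end{proof}

\begin{lem}\label{lem:contract}
Let $\mathcal F\subset\Gamma$ be finite, and let $W\subset\Sigma^0$ be a non-empty connected open set. There is $g\in\Gamma$ such that
both $g\mathcal Fo$ and $g^{-1}\mathcal Fo$ are contained in $W$.
\end{lem}

\begin{proof}
Choose distinct $b_-,b_+\notin\mathcal F$ with $b_\pm o\in W$. Choose $\alpha<\beta$ in the interior of $x(\Sigma)$. By
Lemma~\ref{lem:dense} there are $h_1,h_2\in\Gamma$ such that
\begin{itemize}
\item $x(h_ib_-o)<\alpha$ and $x(h_ib_+o)>\beta$ for $i=1,2$;
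\item the $2|\mathcal F|$ numbers $x(h_ibo)$, with $i=1,2$ and $b\in\mathcal F$, are distinct and lie in $]\alpha,\beta[$.
\end{itemize}
The real fibers of $x$ over these $2|\mathcal F|$ numbers are circles. Each of them meets both $h_1W$ and $h_2W$, because these sets are
connected. The elements $h_ib$ lie in distinct cosets of $\Gamma_x$. By (K), there is $n$ such that
$$T_x^nh_1\mathcal Fo\subset h_2W\quad\text{and}\quad T_x^{-n}h_2\mathcal Fo\subset h_1W .$$
Take $g=h_2^{-1}T_x^nh_1$.
\end{proof}

\subsection{A stationary measure which is not invariant}\label{par:records}
We use record times, as do Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV}. Let $(a_k)_{k\ge1}$ enumerate $\Gamma$. We construct
by induction finite sets $\mathcal F_k\subset\Gamma$, connected open neighborhoods $W_k$ of $o$ with $\overline{W_k}\subset\Sigma^0$, and
elements $g_k\in\Gamma$.
\begin{itemize}
\item $\mathcal F_k$ is the set of products of at most $k^2$ of the elements $a_j^{\pm1}$, $g_j^{\pm1}$ with $j<k$. It contains $1$.
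\item $W_k$ is so small that $\diam(bW_k)\le1/k$ for all $b\in\mathcal F_k$. If $k\ge2$, we also require $W_k\subset W_{k-1}$ and
$g_{k-1}^{\pm1}\mathcal F_{k-1}W_k\subset W_{k-1}$.
\item $g_k$ satisfies $g_k^{\pm1}\mathcal F_ko\subset W_k$.
\end{itemize}
The choice of $g_k$ is possible by Lemma~\ref{lem:contract}. It makes the choice of $W_{k+1}$ possible, by continuity. Set
$$\mu=\sum_{k\ge1}\frac1{k(k+1)}\Big(\frac{1-2^{-k}}2\big(\delta_{g_k}+\delta_{g_k^{-1}}\big)
+\frac{2^{-k}}2\big(\delta_{a_k}+\delta_{a_k^{-1}}\big)\Big).$$
This measure is symmetric, its support is $\Gamma$, and its entropy is finite.

We draw each $f_n$ by first drawing its level $\kappa_n$, that is, the index $k$ in this sum. Note that $\kappa_n\ge k$ with probability
$1/k$. Let $t_k<t_k'$ be the first two times $n$ with $\kappa_n\ge k$. We say that $k$ is a \textbf{record} if $\kappa_{t_k}=k$. Almost
surely there are infinitely many records. Consider the following events:
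\begin{itemize}
\item $t_k>k^2$ or $t'_k-t_k>k^2$, of probability at most $2e^{-k}$;
\item $\kappa_{t_k}=\kappa_{t'_k}=k$, of probability $(k+1)^{-2}$;
\item $k$ is a record and $f_{t_k}\notin\{g_k,g_k^{-1}\}$, of probability at most $2^{-k}$.
\end{itemize}
By the Borel--Cantelli lemma, almost surely none of them occurs for large $k$.

Set $w_n=f_0f_1\cdots f_{n-1}$. Let $k$ be a large record, and let $n>t_k$. Then $w_{t_k}\in\mathcal F_k$, and
$$w_n=w_{t_k}\,(g_{k_1}^{\pm1}b_1)(g_{k_2}^{\pm1}b_2)\cdots(g_{k_r}^{\pm1}b_r),$$
where $k=k_1<\cdots<k_r$ are consecutive records and $b_i\in\mathcal F_{k_i}$. The last factor maps $o$ into $W_{k_r}$. For $i<r$, the
$i$-th factor maps $W_{k_{i+1}}\subset W_{k_i+1}$ into $W_{k_i}$. Hence $w_no\in w_{t_k}W_k$, and this set has diameter at most $1/k$.

So $w_no$ converges almost surely to a point $Z(\omega)$, which lies in $\Sigma^0$. Since $Z(\omega)=f_0Z(\sigma\omega)$, the law $\nu$ of
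$Z$ is stationary. The conditional law of $Z$ given $f_0,\ldots,f_{n-1}$ is $(w_n)_*\nu$, so $(w_n)_*\nu\to\delta_Z$ almost surely.

If $\nu'$ is a stationary probability measure bounded by a multiple of $\nu$, then $(w_n)_*\nu'\to\delta_Z$ as well. Taking expectations
gives $\nu'=\nu$, so $\nu$ is ergodic. If $\nu$ were invariant, it would be the Dirac mass at a fixed point of $\Gamma$. There is no such
point in $\Sigma^0$. This proves Theorem B(1).

\subsection{The remaining surfaces}
Let $\nu$ be an ergodic stationary measure which is not uniform on a finite orbit. It is atomless. If $\mu$ is non-degenerate,
Proposition~\ref{pro:compact} and (R2) show that $S$ has a compact sphere. To prove Theorem B(2), it is therefore enough to show that
$\nu=\nu_\R$ when $S$ is the Cayley cubic and $\Gamma_\mu$ is non-elementary.

The Cayley cubic is the quotient of $(\C^*)^2$ by the inversion, and $\Gamma\subset\PGL_2(\Z)$ acts by monomial maps \cite{CL}. Lift $\mu$
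to $\tilde\mu$ on $\GL_2(\Z)$, and $\nu$ to $\tilde\nu$ on $(\C^*)^2$, by sharing the mass equally between the two preimages of each point.
Then $\tilde\nu$ is $\tilde\mu$-stationary, atomless and compactly supported. Let $G^+$ be the semigroup generated by $\Supp(\tilde\mu)$. It
is unbounded and has no finite orbit on $\P^1(\R)$. Its Zariski closure contains $\SL_2$, so it contains two hyperbolic elements of
$\SL_2(\Z)$ with no common eigenvector.

The vectors of $\R^2$ with a bounded $G^+$-orbit form a proper invariant subspace, which must be $\{0\}$. Applying this to the logarithms of
the moduli, we see that $\tilde\nu$ is carried by the compact torus, which we identify with $\T^2=\R^2/\Z^2$. It gives no mass to cosets of
one-dimensional subtori. Otherwise, the cosets of maximal mass would form a finite invariant family, and their directions would be a finite
orbit in $\P^1(\R)$.

We use the following theorem of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}. {\sl Let $\rho$ be a finitely supported probability
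measure on $\SL_d(\Z)$. Assume that the semigroup generated by its support is strongly irreducible and contains a proximal element. If
$y\in\T^d$ is not a torsion point, then $\rho^{*n}*\delta_y$ converges to the Haar measure.} It will be applied to an auxiliary measure, so
the tail of $\mu$ plays no role.

Fix a non-zero row vector $a\in\Z^2$. Write $e(s)=\exp(2i\pi s)$, and set
$$\varphi(g)=\int e(agt)\,d\tilde\nu(t).$$
Let $w_n=f_0\cdots f_{n-1}$ be the random walk of law $\tilde\mu$. By Furstenberg's martingale argument, $(w_n)_*\tilde\nu$ converges almost
surely to a measure $\nu_\omega$, and $\E\,\nu_\omega=\tilde\nu$. The bounded martingale $\varphi(w_n)$ converges to a limit $c(\omega)$.
Moreover $\sum_n\E|\varphi(w_{n+k})-\varphi(w_n)|^2$ is finite for each $k$. Following Guivarc'h and Raugi, we deduce that almost surely
\begin{equation}\label{eq:GR}
\varphi(w_nb)\longrightarrow c(\omega)\quad\text{for every }b\in G^+ .
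\end{equation}

Fix a typical $\omega$. Let $\eta_n$ be the image of $\tilde\nu$ under the map
$$\T^2\to\Mat_2(\T)\simeq\T^4,\qquad t\mapsto t\cdot(aw_n),$$
where a column is multiplied by a row. Let $\eta$ be a limit point of $(\eta_n)$. Since $\tr(b\,t\,aw_n)=aw_nbt$, Equation~\eqref{eq:GR} gives
\begin{equation}\label{eq:constant}
\int e(\tr(by))\,d\eta(y)=c(\omega)\quad\text{for every }b\in G^+ .
\end{equation}
The image of $\eta$ under the trace is the image of $\nu_\omega$ under $t\mapsto at$. Almost surely it gives no mass to $\Q/\Z$, because
$\E\,\nu_\omega=\tilde\nu$. So $\eta$ gives no mass to torsion points.

Let $\rho$ be the law of the linear map $y\mapsto byb'$ of $\Mat_2(\R)$, where $b$ and $b'$ are independent and uniformly distributed among the
two hyperbolic elements chosen above. The Zariski closure of the semigroup generated by these four maps is the image of $\SL_2\times\SL_2$, so
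this semigroup is strongly irreducible. Each of the four maps is proximal. Since $\tr(byb')=\tr(b'by)$, Equation~\eqref{eq:constant} gives
$$c(\omega)=\int\Big(\int e(\tr\,y')\,d(\rho^{*n}*\delta_y)(y')\Big)\,d\eta(y)$$
for every $n\ge1$. By the theorem quoted above, the right-hand side tends to $0$. Hence $c(\omega)=0$ almost surely, and
$\varphi(1)=\E\,c=0$.

All the non-trivial Fourier coefficients of $\tilde\nu$ thus vanish, so $\tilde\nu$ is the Haar measure of $\T^2$. Its image on the Cayley
cubic is $\nu_\R$. This completes the proof of Theorem B. \qed

\end{document}
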